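\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem \ref{thm:main}}
\newtheorem*{thmB}{Theorem \ref{thm:loc}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{exa}{Example}
\newcommand{\cO}{\mathcal O}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\fA}{\mathfrak A}\newcommand{\fL}{\mathfrak L}
\newcommand{\fM}{\mathfrak M}\newcommand{\fP}{\mathfrak P}
\newcommand{\fS}{\mathfrak S}\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}\newcommand{\fz}{\mathfrak z}
\newcommand{\bL}{\mathbf L}\newcommand{\bN}{\mathbf N}
\newcommand{\bV}{\mathbf V}\newcommand{\W}{\mathbb W}
\newcommand{\B}{\mathbb B}\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
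\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rec}{rec}\DeclareMathOperator{\JL}{JL}
\DeclareMathOperator{\Spa}{Spa}\DeclareMathOperator{\Spd}{Spd}

\begin{document}
\title[Wild Deligne--Lusztig spaces]{Wild Deligne--Lusztig spaces and Langlands parameters for general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a non-archimedean local field of any characteristic. We attach a space of Deligne--Lusztig type to each local order in $M_n(F)$ which contains, and is normalised by, a root of an Eisenstein polynomial of degree $n$. It is a finite \'etale cover of a determinantal hypersurface, and the torus generated by the root may be wildly ramified.

We prove that the type of every totally wild supercuspidal representation of $\GL_n(F)$ is cut out of the cohomology of such a space by a character, with the Langlands parameter as its multiplicity space, up to duality and an explicit twist. This expresses the parameter in terms of the type. The proof localises the cohomology of the Lubin--Tate tower, and this step applies to all totally ramified supercuspidal representations.
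\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a non-archimedean local field with ring of integers $\cO$ and residue field $k=\mathbb F_q$ of characteristic $p$. An irreducible supercuspidal representation $\pi$ of $G=\GL_n(F)$ can be described in two ways. By Bushnell and Kutzko \cite{BK} it is compactly induced, and by Pa\v{s}k\=unas \cite{Pas} it has a unique type on $K=\GL_n(\cO)$. By the local Langlands correspondence it also has a parameter $\rec(\pi)$, an irreducible representation of the Weil group $W_F$. We call $\pi$ \emph{totally ramified} if it is fixed by no non-trivial unramified twist, and \emph{totally wild} if moreover $n$ is a power of $p$.

The cohomological construction of types goes back to Deligne and Lusztig \cite{DL,Lus}, whose varieties belong to unramified tori. Stasinski \cite{Sta} showed that these miss some representations and introduced extended varieties for tamely ramified tori. He asked whether, for $p\nmid n$, the latter afford all supercuspidal types, and whether there is a construction in the wildly ramified case. Ivanov treated ramified quadratic tori of $\GL_2$, including wild ones in characteristic two \cite{Iv1,Iv2}. A general theory for tame tori has recently been given by Ivanov and Nie \cite{IN}.

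Varieties of the same kind occur as reductions of affinoids in the Lubin--Tate tower, where they realise the parameter along with the type. This is known in unramified cases \cite{Yos,BW,Tak}, in tamely ramified cases \cite{Tok,Oni}, and for simple supercuspidal representations, including the wild ones \cite{IT}. The totally wild case is the essential one: Bushnell and Henniart \cite{BHeff} reduce the description of an arbitrary parameter to it, up to a tamely ramified character. They also find the parameters of the simple supercuspidal representations \cite{BHepi}, and the ramification of the parameters of Carayol representations \cite{BHcar}.

The purpose of this paper is to construct wild Deligne--Lusztig spaces and to show that they realise both the type and the parameter of \emph{every} totally wild representation. There is no restriction on $F$, on $p$, or on the depth.

We now describe the contents. Let $\fA\subset\fM=M_n(\cO)$ be the standard Iwahori order and $\Pi$ a generator of its radical $\fP$. Then $\varpi=\det\Pi$ is a prime element of $F$, and $F[\Pi]/F$ is totally ramified of degree $n$. A \emph{$\Pi$-order} is an $\cO$-order $\fL\subseteq\fA$ of $M_n(F)$ which contains $\Pi$ and is normalised by it. Put $L=\fL^\times$. We call $(\fL,\tau)$ an \emph{inducing pair} for $\pi$ if $\pi\cong\cInd_{\Pi^{\mathbb Z}L}^G\tau$, and we call the pair \emph{monomial} if $\fL$ is a local ring and $\tau$ is a character. Section~\ref{sec:alg} obtains a monomial pair from the Bushnell--Kutzko type of any totally wild $\pi$.

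Let $\fL$ be a local $\Pi$-order and let $b_1,\dots,b_n\in\fL$ lift a $k$-basis of $\fL/\Pi\fL$. Consider the rigid analytic hypersurface over $F$
\begin{equation}\label{eq:X}
X_\fL=\Big\{(x_1,\dots,x_n)\ \Big|\ |x_j|<1,\ \det\Big(\Pi+\sum_j x_jb_j\Big)=0\Big\}.
\end{equation}
Choose $r\geq1$ with $\varpi^r\fM\subseteq\fL$, and let $S_r$ be the abelianisation of $L/(1+\varpi^r\fM)$. In Section~\ref{sec:spaces} we show that the Lang equation
\[
\varphi(g)g^{-1}=\Pi+\sum_j[x_j^\flat]\,b_j,
\]
in the Greenberg group of $L$, defines an $S_r$-torsor over $X_\fL$. Here $[x_j^\flat]$ is the Teichm\"uller lift of a tilt of $x_j$; in characteristic $p$ it is simply $x_j$. Inducing the torsor from $L$ to $K$ gives a space $\widetilde X_{\fL,r}$ with commuting actions of $\GL_n(\cO/\varpi^r)$ and $S_r$. It does not depend on a character. Our main result is the following.

\begin{thmA}
Let $(\fL,\chi)$ be a monomial inducing pair for a totally ramified $\pi$, with $\chi$ trivial on $1+\varpi^r\fM$. Let $\eta$ be the unramified character of $W_F$ with value $(-1)^{n-1}\chi(\Pi)$ on a geometric Frobenius. Then $H^i_c(\widetilde X_{\fL,r})_\chi=0$ for $i\ne n-1$, and
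\[
H_c^{n-1}(\widetilde X_{\fL,r})_\chi\cong\Ind_L^K\chi\ \boxtimes\ (\rec(\pi)^\vee\otimes\eta)\big(\tfrac{1-n}2\big)
\]
as representations of $K\times W_F$. The first factor is the type of $\pi$.
\end{thmA}

Thus the parameter is the cohomology of a rank one sheaf on \eqref{eq:X}, and the sheaf is read off from the inducing character. The hypersurface is compared with an open subspace $\cM_\fL$ of the Lubin--Tate space at infinite level. Section~\ref{sec:loc} proves that this subspace accounts for all of $\pi$. Let $D$ be the division algebra of invariant $1/n$ and $\JL(\pi)$ the Jacquet--Langlands transfer of $\pi$ to $D^\times$.

\begin{thmB}
Let $(\fL,\tau)$ be any inducing pair for a totally ramified $\pi$. Then $\Hom_L(\tau,H_c^i(\cM_\fL))$ vanishes for $i\neq n-1$. For $i=n-1$ it is $\tau_D^\vee\boxtimes\rec(\pi)^\vee(\frac{1-n}2)$, where $\tau_D$ is a representation of an explicit open subgroup of $D^\times$ which induces $\JL(\pi)$.
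\end{thmB}

In Section~\ref{sec:res} we give a version in terms of vanishing cycles on a variety over $\mathbb F_q$. The last section lists what remains open.

Several ideas are borrowed. We enlarge the action of a finite group to that of a connected group, as in \cite{DL,Lus}. The Clifford theory follows the reduction process of Boyarchenko and Drinfeld \cite{BD}, and the use of the Dieudonn\'e determinant comes from \cite{Bo1}. The passage from $\cM_\fL$ to $X_\fL$ is a non-parahoric form of Gleason's local model correspondence \cite{Gl}, and the resulting formula is in the spirit of Gaitsgory's central sheaves \cite{Ga}. The parameter is identified by non-abelian Lubin--Tate theory, so we do not obtain a new proof of the correspondence itself.

\section{Notation and general facts}

Fix a prime $\ell\ne p$ and a square root of $q$ in $\Ql$. Representations are smooth and over $\Ql$. We normalise $\rec$ so that prime elements correspond to geometric Frobenius elements, and $v:W_F\to\mathbb Z$ takes the value $1$ on the latter. We write $\alpha(x)=\Pi x\Pi^{-1}$ and $k_m=\mathbb F_{q^m}$.

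\subsection{Lang sheaves}
For a perfect $k$-algebra $R$, let $\W(R)$ be the ring of ramified Witt vectors relative to $\cO$, with its $q$-Frobenius $\varphi$. In characteristic $p$ it is $R[[\varpi]]$. For an $\cO$-lattice $\mathfrak a$ put $\mathfrak a(R)=\mathfrak a\otimes_\cO\W(R)$. An order $\fL$ defines the connected group $\bL(R)=\fL(R)^\times$, with $\bL(k)=L$. All ideals will be open and two-sided. An ideal $\fn$ inside the radical defines $\bN(R)=1+\fn(R)$, with $\bN(k)=N$. The sheaves and homogeneous spaces of these groups that we use come from finite-dimensional quotients. We refer to perfections of varieties simply as varieties.

For such a group $\mathbf H$, the Lang map $g\mapsto\varphi(g)g^{-1}$ is a right torsor under $H=\mathbf H(k)$. For any $H$-torsor $f$ and representation $\tau$ of $H$ we put $\cF_\tau=\Hom_H(\tau,f_*\Ql)$. On $\mathbb G_a$, a fixed non-trivial character $\psi$ of $k$ gives the Artin--Schreier sheaf $\cF_\psi$.

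A rank one local system on $\mathbf H$ is \emph{multiplicative} if its pull-back under multiplication is its external square. If it is defined over $k_m$, it is then the Lang sheaf, for $\varphi^m$, of its trace function on $\mathbf H(k_m)$. Hence two multiplicative sheaves over $k_m$ are geometrically isomorphic if and only if their trace functions on $\mathbf H(k_m)$ agree.

\begin{lem}\label{lem:mult}
Let $\mathbf H$ be a group $\bN$, or the group $\bL$ of a local order. For every character $\chi$ of $H$, the sheaf $\cF_\chi$ is multiplicative.
\end{lem}
\begin{proof}
A character of $N$ extends to the units of the local order $\cO+\fn$, so it suffices to treat $\bL$. Let $x=\varphi(g)g^{-1}\in\bL(k_m)$. The trace of Frobenius at $x$ is $\chi(y)$, where $y=g^{-1}\varphi^m(g)\in L$.

The right $\fL$-module $\fL(k_m)$ is free of rank $m$, and has the automorphism $T_x(z)=\varphi^{-1}(xz)$. After extension of scalars to $\W(\bar k)$, the map $z\mapsto(\varphi^iz)_{0\le i<m}$ identifies the module with $\fL(\bar k)^m$. Then $T_x$ multiplies the $i$th coordinate by $\varphi^i(x)$ and shifts cyclically. Conjugation by $\operatorname{diag}(g,\dots,\varphi^{m-1}g)$ turns it into the cyclic permutation matrix with one entry $1$ replaced by $y$. Modulo any $\varpi^r$, the centraliser of this matrix is the unit group of a connected ring variety, hence is connected. By Lang's theorem the two matrices are therefore conjugate over $\fL/\varpi^r$.

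Let $\operatorname{Det}:\GL_m(\fL)\to L^{\rm ab}$ be the Dieudonn\'e determinant. We obtain $\chi(y)=\chi(\operatorname{Det}(T_1^{-1}T_x))$, and $T_1^{-1}T_x$ is multiplication by $x$. So the trace function is a character of $\bL(k_m)$ for all $m$. The lemma follows from Chebotarev's theorem.
\end{proof}

Let $\fL$ be local and let $S$ be a finite abelian quotient of $L$. By the lemma, the $S$-torsor $\bL_S=\bL/\ker(L\to S)\to\bL$ is canonically a connected central extension of $\bL$ by $S$. If $\lambda:\bL\to\bL_S$ is the quotient map of varieties, then
\begin{equation}\label{eq:lambda}
\lambda(g)=\varphi(\tilde g)\tilde g^{-1}\quad\text{for any lift $\tilde g\in\bL_S$ of $g$},
\end{equation}
because both sides lift the Lang map and send $1$ to $1$.

\subsection{Balls}
We use the v-sheaves and diamonds of \cite{Sch}, and regard rigid spaces as diamonds. Let $C$ be the completion of an algebraic closure of $F$. The cohomology of a space over $\Spd F$ means that of its base change to $C$. For $\ell$-adic coefficients we choose stable lattices, argue modulo $\ell^m$, and pass to the limit. The torsion groups which result are summands of the cohomology of Lubin--Tate spaces of finite level, and so are finite (see \cite[\S2.5]{Str}).

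Let $\B$ be the closed ball $(R,R^+)\mapsto R^+$. An \'etale sheaf is \emph{overconvergent} if its pull-back to each geometric point $\Spa(C',C'^+)$ is constant. Absolute values of functions are always taken at rank one generisations. Thus a local system, restricted to a subset given by inequalities and extended by zero, is overconvergent.

\begin{lem}\label{lem:balls}
\textup{(i)} Let $f:T'\to T$ be a map of small v-sheaves over $C^\flat$ which is v-locally a projection $T\times B\to T$, where $B$ is the union of an increasing sequence of copies of $\B^{\mathbb N}$. Then $R\Gamma(T,\cK)=R\Gamma(T',f^*\cK)$ for every overconvergent sheaf $\cK$ killed by a power of $\ell$.

\textup{(ii)} Over a geometric point, $R\Gamma(\B^d,\cF_\psi(\sum\delta_jz_j))=0$ if $\max|\delta_j|\ge1$.
\end{lem}
\begin{proof}
(i) We may assume that $f$ is a projection and, taking a derived limit, that $B=\B^{\mathbb N}$. By base change and continuity \cite[Propositions 17.6 and 14.9]{Sch}, we are reduced to the acyclicity of $\B^d$ over a geometric point.

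(ii) The cohomology of a local system on an affinoid is independent of the ring of integral elements \cite[\S3.2]{Hub}, so we may assume the point has rank one. After a linear substitution the function is $\delta z_1$ with $|\delta|\ge1$. The cover $w^q-w=\delta z_1$ is again a polydisc, with $|w|\le|\delta|^{1/q}$. Its cohomology therefore has no $\psi$-part.
\end{proof}

\section{Orders and inducing pairs}\label{sec:alg}

Let $\fL$ be a $\Pi$-order. Its radical is $\fr=\fL\cap\fP$. The algebra $\fL/\fr\subseteq k^n$ is a product of copies of $k$, permuted transitively by $\alpha$. For $a,a'\in\fL$ and $b\in\fr$, put $b'=b(1+ab)^{-1}=(1+ba)^{-1}b$. Then
\begin{equation}\label{eq:id}
1+(a+a')b=(1+a'b')(1+ab),\qquad 1+b(a+a')=(1+ba)(1+b'a').
\end{equation}
For an ideal $\fn\subseteq\fr$ and a character $\chi$ of $N$, define
\[
\fS(\chi)=\{a\in\fL\mid\chi(1+ab)=\chi(1+ba)\text{ for all }b\in\fn\}.
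\]

\begin{lem}\label{lem:stab}
The set $\fS=\fS(\chi)$ is an order containing $\fn$. The stabiliser of $\chi$ in $L$ is $\fS^\times$, and that of $\cF_\chi$ in $\bL(\bar k)$ is $\fS(\bar k)^\times$. If $\alpha$ preserves $\fn$ and $\chi$, then $\fS$ is a $\Pi$-order.
\end{lem}
\begin{proof}
Clearly $\fS$ contains $\cO$ and is closed under products. It is closed under sums by \eqref{eq:id}. If $u$ is invertible in $M_n(F)$, then $1+ub=u(1+bu)u^{-1}$. So $\fS\cap L$ is the stabiliser of $\chi$, whence $\fn\subseteq\fS$. Taking $u=\Pi$ gives the last assertion.

Let $\fS_m\subseteq\fL(k_m)$ be the ring defined in the same way by the trace function of $\cF_\chi$ on $\bN(k_m)$. It is a $\varphi$-stable $\W(k_m)$-module, so it is generated by $\fS_m\cap\fL$. For $a\in\fL$, the maps $b\mapsto1+ab$ and $b\mapsto1+ba$ are homomorphisms to $\bN$ from the connected group $\fn$ with law $b_1+b_2+b_1ab_2$. By Lemma~\ref{lem:mult}, $a\in\fS_m$ if and only if the two pull-backs of $\cF_\chi$ are geometrically isomorphic. This condition is independent of $m$. Hence $\fS_m=\fS(k_m)$, and the stabiliser of $\cF_\chi$ in $\bL(k_m)$ is $\fS(k_m)^\times$.
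\end{proof}

Suppose that $\fS(\chi)=\fL$, and let $\fz$ be the ideal $\{b\in\fr\mid\fr b+b\fr\subseteq\fn\}$. For $a\in\fr$ and $b\in\fz$ put $\{a,b\}=\chi(1+ab)\chi(1+ba)^{-1}$.

\begin{lem}\label{lem:pair}
We have $\{a,b\}=\chi([1+a,1+b])$. The pairing is biadditive, and $\{ca,b\}=\{a,bc\}$ and $\{ac,b\}=\{a,cb\}$ for $c\in\fL$. In particular $\{\fr^2,\fz\}=1$, and the orthogonal of an ideal is an ideal.
\end{lem}
\begin{proof}
Modulo $\ker\chi$, the group $N$ is central in $L$. Put $u=1+a$. By \eqref{eq:id} with $a'=1$, conjugation by $u$ multiplies $1+bu$ by $\{a,b\}$. As $1+bu\in(1+b)N$, the first formula follows. It shows that $\{a,b\}$ is additive in $b$ and trivial for $b\in\fn$. Additivity in $a$ then follows from \eqref{eq:id}, since $b'\equiv b$ modulo $\fn$. Finally, $c\in\fS(\chi)$ gives $\chi(1+cab)=\chi(1+abc)$ and $\chi(1+bac)=\chi(1+cba)$.
\end{proof}

From now on $\pi$ is a totally ramified supercuspidal representation. Its restriction to $G^0=\det^{-1}(\cO^\times)$ is irreducible. For an inducing pair $(\fL,\tau)$ this restriction is $\cInd_L^{G^0}\tau$, so $\tau|_L$ is irreducible too.

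\begin{lem}\label{lem:exist}
For a suitable $\Pi$, the representation $\pi$ has an inducing pair. It has a monomial one if the prime-to-$p$ part of $n$ divides $q-1$, in particular if $\pi$ is totally wild.
\end{lem}
\begin{proof}
We may assume $n>1$. By \cite[\S\S6.2 and 8.4]{BK}, $\pi$ is induced from a representation $\Lambda$ of $E^\times J$, where $E=F[\Pi]$ for some $\Pi$ and $J$ is the unit group of the local $\Pi$-order $\mathfrak J=\cO_E+\mathfrak J^1$. This proves the first claim.

By \cite[\S\S3.1, 3.4 and 5.1]{BK}, there is an $\alpha$-stable ideal $\mathfrak H^1$ containing $\Pi$ and $(\mathfrak J^1)^2$ such that $\Lambda$ is scalar on $1+\mathfrak H^1$. The resulting pairing on $\mathfrak J^1/\mathfrak H^1$ is non-degenerate, and $\Lambda$ restricts to the Heisenberg representation of $1+\mathfrak J^1$. Now $\alpha^n$ has $p$-power order on $\mathfrak J^1/\mathfrak H^1$, so by hypothesis the eigenvalues of $\alpha$ lie in $k$. Lines are isotropic. Passing repeatedly to the orthogonal of an eigenline modulo that line, we find an $\alpha$-stable Lagrangian $\mathfrak l/\mathfrak H^1$.

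Put $\fL=\cO+\mathfrak l$. Then $\Lambda|_L$ is a sum of distinct characters, permuted simply transitively by $J/L$. Replace $\Pi$ by an element of $\Pi J$ fixing one of them. Then $\fL$ is a $\Pi$-order and $\Lambda$ is induced from a character of $\Pi^{\mathbb Z}L$.
\end{proof}

\section{Wild Deligne--Lusztig spaces}\label{sec:spaces}

\subsection{The construction}
Let $(R,R^+)$ be an affinoid perfectoid $k$-algebra. For a lattice $\mathfrak a$ put $\mathfrak a^\circ=\bigcup_\epsilon[\epsilon]\mathfrak a(R^+)$, where $\epsilon$ runs through the pseudo-uniformisers. An element of $\W(R)$ lies in $\cO^\circ$ if and only if all its Teichm\"uller coefficients lie in some $\epsilon R^+$. By elementary divisors it follows that
\begin{equation}\label{eq:sat}
\mathfrak a^\circ\cap\mathfrak b(R)=\mathfrak b^\circ\qquad\text{for lattices }\mathfrak b\subseteq\mathfrak a.
\end{equation}
For an order $\fL\subseteq\fM$ containing $\Pi$, define v-sheaves by
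\[
\cG_\fL=1+\fL^\circ,\qquad\cN_\fL=(\Pi+\fL^\circ)\cap\bL(R),\qquad
\widetilde\cM_\fL=\{g\in\bL(R)\mid\varphi(g)g^{-1}\in\cN_\fL\}.
\]
Thus $\widetilde\cM_\fL\to\cN_\fL$ is an $L$-torsor. Over $C^\flat$, Lemma~\ref{lem:balls}(i) applies to $\cG_\fL$-torsors.

For $A\in\cN_\fL$, the element $\xi=\det A\in\varpi+\cO^\circ$ is primitive of degree one and a unit in $\W(R)$. It generates the kernel of $\theta:\W(R^+)\to R^{\sharp+}$ for an untilt $R^\sharp$ over $F$ (see \cite[\S6.2]{SW}). This defines a map $\cN_\fL\to\Spd F$.

\begin{lem}\label{lem:X}
For a $\Pi$-order $\fL$, the quotient of $\cN_\fL$ by right multiplication by $\cG_\fL$ is the hypersurface $X_\fL$ of \eqref{eq:X}.
\end{lem}
\begin{proof}
The ideal $\Pi\fL$ contains $\varpi$ and has index $q^n$, so $b_1,\dots,b_n$ exist. Let $A\in\cN_\fL$. By Nakayama's lemma the $b_j$ generate $\fL(R^+)/A\fL(R^+)$. Applying this to $[\epsilon]^{-1}(A-\Pi)$, we may move $A$ in its coset to the form $\Pi+\sum w_jb_j$ with $w_j\in\cO^\circ$. The elements $x_j=\theta(w_j)$ define a point of $X_\fL$.

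At each point of $\Spa(R^\sharp,R^{\sharp+})$ the matrix $\theta(A)$ is singular. So $M_n/\theta(A)M_n$ has dimension at least $n$, and the $b_j$ are a basis of it. Hence $x$ depends only on the coset.

Conversely, given $x\in X_\fL$ we may choose, v-locally, elements $x_j^\flat$ with $\theta([x_j^\flat])=x_j$. Then $\Pi+\sum[x_j^\flat]b_j$ is a point of $\cN_\fL$ above $x$. If $A$ as above is another, then $w_j-[x_j^\flat]$ lies in $\xi\W(R^+)\cap\cO^\circ$, which is $\xi\cO^\circ$ by \eqref{eq:sat}. The adjugate of $A$ lies in $\fL(R^+)$ by the Cayley--Hamilton theorem. Thus $\xi\fL^\circ\subseteq A\fL^\circ$, and the two matrices lie in the same coset.
\end{proof}

Let $\fL$ be local. The \'etale map $\bL_S\to\bL$ is an isomorphism on formal neighbourhoods of the identity, so $\cG_\fL$ lifts canonically to a subgroup of $\bL_S$. Therefore the $S$-torsor $\cN_\fL\times_\bL\bL_S$ descends to a finite \'etale $S$-torsor $X_{\fL,S}\to X_\fL$. In particular the sheaves $\cF_\chi$ descend to $X_\fL$.

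\begin{defn}
The \emph{wild Deligne--Lusztig space} of level $r$ attached to a local $\Pi$-order $\fL$ is $\widetilde X_{\fL,r}=X_{\fL,S_r}\times^LK$.
\end{defn}

The groups $S_r$ and $K$ act on the two factors. For a character $\chi$ of $S_r$ we have
\begin{equation}\label{eq:ind}
H^i_c(\widetilde X_{\fL,r})_\chi=\Ind_L^K\chi\boxtimes H^i_c(X_\fL,\cF_\chi).
\end{equation}

\subsection{The Lubin--Tate space}
The group $\cG_\fL$ also acts on $\widetilde\cM_\fL$ by left multiplication, covering $A\mapsto\varphi(c)Ac^{-1}$. Put
\[
\cM_\fL=\cG_\fL\backslash\widetilde\cM_\fL,\qquad D_\fL=\{h\in\bL(\bar k)\mid\varphi(h)=\alpha(h)\}.
\]
The equation $\varphi=\alpha$ defines the division algebra $D$ inside $M_n(\W(\bar k)[1/\varpi])$. It has $\Pi$ as a prime element, and $D_\fA=\cO_D^\times$. Over $C$, the group $D_\fL$ acts on $\cM_\fL$ on the left. We need two known results.

\smallskip
(LT1) \emph{The v-sheaf $\cM=\cM_\fM$ is the height zero part of the Lubin--Tate space at infinite level, for the formal $\cO$-module over $k$ of dimension one and height $n$ with Frobenius endomorphism $\Pi$.}

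Here $A$ describes the shtuka of a deformation in a basis lifting the standard one, $\cG_\fM$ changes that basis, and the columns of $g$ are a basis of the Tate module. See \cite[Chapter I]{Gen} in characteristic $p$. In characteristic zero, see \cite[\S\S17.5 and 25.1]{SW} and the description of formal neighbourhoods in \cite[Theorem 3]{Gl}, applied to the restriction of scalars to $\mathbb Q_p$. In particular $K$ acts freely, and the quotients by its open subgroups are smooth, partially proper rigid spaces of dimension $n-1$.

The actions of $K$ and $\cO_D^\times$ extend to the group of pairs $(\gamma,d)\in G\times D^\times$ whose determinant and reduced norm have the same valuation. The pair $(\Pi,\Pi)$ acts as $\alpha$. So $d$ acts on $\Hom_{G^0}(\pi,H^i_c(\cM))$ by $f\mapsto(\gamma,d)f\pi(\gamma)^{-1}$, where $H_c^i(\cM)$ is the direct limit over finite levels. An element $w\in W_F$ acts through the $F$-structure, and $\Pi^{v(w)}w$ commutes with $D^\times$. We call $w\mapsto\Pi^{v(w)}w$ the \emph{corrected} action; it is the usual one given by the Weil descent datum.

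\smallskip
(LT2) \emph{The space $\Hom_{G^0}(\pi,H_c^i(\cM))$ vanishes for $i\ne n-1$. For $i=n-1$, with the corrected action, it is $\JL(\pi)^\vee\boxtimes\rec(\pi)^\vee(\frac{1-n}2)$.}

This is non-abelian Lubin--Tate theory \cite{Boy,HT,Mie}.

\smallskip
The \emph{residue disc} of a closed point of a variety consists of the $R^+$-points which reduce to it modulo topologically nilpotent elements. It is open in the functor of $R$-points.

\begin{lem}\label{lem:open}
Let $\Pi\in\fL'\subseteq\fL\subseteq\fM$ be orders. Then $\cM_{\fL'}$ is the open subspace of $\cM_\fL$ on which $g\bL'$ lies in the residue disc of the base point of $\bL/\bL'$. Moreover $\cM_\fA=\cM$.
\end{lem}
\begin{proof}
Choose $r\geq1$ with $\varpi^r\fL\subseteq\fL'$. The map to $\bL/\bL'$ from the reduction of $\bL$ modulo $\varpi^r$ has \'etale local sections. So the condition means that locally $g=cg'$ with $c\in\cG_\fL$ and $g'\in\bL'(R)$. By \eqref{eq:sat}, $g'$ lies in $\widetilde\cM_{\fL'}$ and is unique up to $\cG_{\fL'}$.

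For $\fA\subseteq\fM$ the homogeneous space is the flag variety, which is proper. At a geometric point, the flag $\mathcal V$ defined by $g$ satisfies $\varphi(\mathcal V)=A\mathcal V$. Its reduction is therefore stable under $\varphi^{-1}\Pi$. This operator is nilpotent, so a stable subspace of dimension $i$ is $\ker\Pi^i$. Hence the reduction is the standard flag.
\end{proof}

Let $\fL$ be a $\Pi$-order. For a point $A$ of $\cN_\fL$ over $C$, let $\nu(A)<1$ be the largest absolute value of a coordinate of the image of $A$ in the algebra $(\fL/\Pi\fL)\otimes_kR^+$. It is unchanged when $A$ is multiplied on either side by elements of $\bL(R^+)$. In particular $\nu$ descends to $\cM_\fL/L$ and to $X_\fL$, where it is $\max|x_j|$.

\begin{lem}\label{lem:supp}
Let $Y$ be $X_\fL$ or $\cM_\fL/L'$, with $L'$ open in $L$. Let $\widetilde Y$ be $\cN_\fL$ or $\widetilde\cM_\fL/L'$, respectively. For an overconvergent sheaf $\cK$ on $Y$ killed by a power of $\ell$,
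\[
H^i_c(Y,\cK)=\varinjlim_{t\to1}H^i(\widetilde Y,\cK_{\nu<t}).
\]
Consequently, for $\fL$ local and $\chi$ a character of $L$, there is an isomorphism $H_c^i(X_\fL,\cF_\chi)\cong H_c^i(\cM_\fL/L,\cF_\chi)$, equivariant for the uncorrected action of $W_F$.
\end{lem}
\begin{proof}
The map $\widetilde Y\to Y$ is a $\cG_\fL$-torsor and $Y$ is partially proper. By Lemma~\ref{lem:balls}(i) it suffices to show that the closed sets $\{\nu\le t\}$ are quasi-compact. This is clear for $X_\fL$. In the other case we may take $L'=L$.

Choose $\epsilon\in C^\flat$ with $t<|\epsilon|<1$. At a geometric point with $\nu\le t$ we have $A\equiv\Pi$ modulo $[\epsilon_0]$, where $\epsilon_0=\epsilon^{1/q^m}$ for some $m$. By the definition of $\nu$, there is a $c\equiv1$ modulo $[\epsilon_0]$ with $A\equiv\Pi c$ modulo $[\epsilon]$. If $m\geq1$, then $\varphi(c)Ac^{-1}\equiv\Pi$ modulo $[\epsilon_0^q]$. Repeating this, we reach $A\equiv\Pi$ modulo $[\epsilon]$. The matrices with this property and $\theta(\det A)=0$ form a closed subspace of $\B^{\mathbb N}$, which is quasi-compact.

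The last assertion follows because $\widetilde\cM_\fL/L=\cN_\fL$.
\end{proof}

\section{Localisation}\label{sec:loc}

For a $\Pi$-order $\fL$ and a finite-dimensional representation $\tau$ of $L$, put
\[
H(\fL,\tau)=\bigoplus_iH^i_c(\cM_\fL/L,\cF_\tau)=\bigoplus_i\Hom_L(\tau,H_c^i(\cM_\fL)).
\]
Let $\fL'\subseteq\fL$ be $\Pi$-orders. By Lemma~\ref{lem:open}, the translates $h\cM_{\fL'}$ with $h\in D_\fL/D_{\fL'}$ are disjoint and open in $\cM_\fL$. Extension by zero gives a map
\begin{equation}\label{eq:map}
\Ind_{D_{\fL'}}^{D_\fL}H(\fL',\tau')\longrightarrow\bigoplus_iH^i_c(\cM_\fL/L',\cF_{\tau'})=H(\fL,\Ind_{L'}^L\tau').
\end{equation}
These maps are transitive. Whether \eqref{eq:map} is bijective is unaffected if we replace $\Pi$ by $\Pi'\in\Pi L'$. Indeed, by Lang's theorem $\Pi'=\varphi(h)\Pi h^{-1}$ for some $h\in\bL'(\bar k)$, and left translation by $h$ identifies the two situations over $C$.

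We first treat a single step of Clifford theory.

\begin{prop}\label{prop:step}
Let $\fn\subseteq\fn'\subseteq\fr$ be $\alpha$-stable ideals of $\fL$ with $\fr\fn'+\fn'\fr\subseteq\fn$. Let $\chi'$ be an $\alpha$-invariant character of $N'$ with $\fS(\chi'|_N)=\fL$. Put $\fL'=\fS(\chi')$, and let $\tau'$ be a representation of $L'$ on which $N'$ acts by $\chi'$. Then \eqref{eq:map} is bijective.
\end{prop}
\begin{proof}
\emph{An orbit map.} Let $\bV=\bN'/\bN$ be the vector group of $\fn'/\fn$. Consider the sheaf $\cF_{\chi'}(g^{-1}ug)\otimes\cF_{\chi'}(u)^{-1}$ on $\bL\times\bN'$. It is multiplicative in $u$ by Lemma~\ref{lem:mult}. On $\bL\times\bN$ all its Frobenius traces are $1$ by Lemma~\ref{lem:stab}, so it descends to $\bL\times\bV$. The Serre dual of $\bV$, which classifies families of multiplicative sheaves, is the dual vector group $\bV^*$ (see \cite[Appendix A]{Bo2}). Hence there is a $k$-morphism $a:\bL\to\bV^*$ with
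\begin{equation}\label{eq:a}
\cF_{\chi'}(g^{-1}ug)\cong\cF_{\chi'}(u)\otimes\cF_\psi(\langle a(g),u\rangle).
\end{equation}
It commutes with $\varphi$ and $\alpha$, and $a(hg)=a(h)+h\cdot a(g)$. Thus $a$ is the orbit map of $0$ for an affine action of $\bL$ on $\bV^*$. By Lemma~\ref{lem:stab} the stabiliser is $\bL'$.

\emph{The orbit is closed.} The group $\bL^1=1+\fr$ acts trivially on $\bV$. It therefore acts on $\bV^*$ by translations, through a closed subgroup $P$. The orbit is the inverse image of the orbit of $0$ in the affine variety $\bV^*/P$ under the torus $T=\bL/\mathbb G_m\bL^1$. Let $M$ be the monoid of weights of the $T$-eigenfunctions which do not vanish at $0$. The closure of the $T$-orbit is $\operatorname{Spec}\bar k[M]$. Now $M$ is $\alpha$-stable. Since $\alpha$ permutes the factors of $\fL/\fr$ transitively, every $\alpha$-orbit of weights of $T$ has sum zero. Hence $M$ is a group, and $T$ is transitive on $\operatorname{Spec}\bar k[M]$. So $a:\bL/\bL'\to\bV^*$ is a closed immersion.

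\emph{The open part.} Put $\varphi'=\alpha^{-1}\varphi$, and define on $\widetilde Y=\widetilde\cM_\fL/L'$ the function
\[
\delta(g)=\varphi'(a(g))-a(g).
\]
We use the maximum norm in $k$-rational coordinates on $\bV^*$. As $|\varphi'(a)|=|a|^q$, we have $|\delta|<1$ exactly when $|a|\le1$ and the reduction of $a$ is fixed by $\varphi'$. Since $a$ is a closed immersion, this says that $g\bL'$ lies in the residue disc of a $\varphi'$-fixed point of $\bL/\bL'$. By Lang's theorem these points form the set $D_\fL/D_{\fL'}$. By Lemma~\ref{lem:open}, $\{|\delta|<1\}$ is therefore the inverse image of the union of the $h\cM_{\fL'}/L'$.

\emph{The closed part.} Let $\cK$ be $\cF_{\tau'}$ restricted to $\{|\delta|\ge1,\ \nu<t\}$ and extended by zero. By Lemma~\ref{lem:supp} it remains to prove that $R\Gamma(\widetilde Y,\cK)=0$.

Let $e_1,\dots,e_d\in\fn'$ lift a basis of $\fn'/\fn$. For $z\in\B^d$ put $u=1+\sum[z_j]e_j\in\bN'(R^+)$. For $g\in\widetilde\cM_\fL$ solve, v-locally,
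\begin{equation}\label{eq:u}
\varphi(u')u'^{-1}=\varphi(g)^{-1}\alpha(u)\varphi(g)\cdot g^{-1}u^{-1}g,\qquad u'\in\bN'(R).
\end{equation}
The solution is unique up to $N'\subseteq L'$. If $A=\varphi(g)g^{-1}$, then the Lang image of $gu'$ is $\alpha(u)Au^{-1}$. This lies in $\cN_\fL$, because $\alpha(u)\Pi u^{-1}=\Pi$, and has the same determinant as $A$. We obtain a map over $C$
\[
\mu:\B^d\times\widetilde Y\longrightarrow\widetilde Y,\qquad(z,gL')\longmapsto gu'L'.
\]
It preserves $\nu$ and $a$, and it is the identity for $z=0$. Thus $R\Gamma(\widetilde Y,\cK)$ is a direct summand of $R\Gamma(\widetilde Y,R\mathrm{pr}_*\mu^*\cK)$, where $\mathrm{pr}$ is the projection to $\widetilde Y$.

By base change \cite[Proposition 17.6]{Sch}, we may compute $R\mathrm{pr}_*\mu^*\cK$ over a geometric point $gL'$. The sheaf $\mu^*\cK$ is zero on the fibre unless $|\delta(g)|\ge1$ and $\nu<t$. In that case the $L'$-torsor on the fibre is induced from the $N'$-torsor \eqref{eq:u}. So $\mu^*\cK$ is a sum of copies of the pull-back of $\cF_{\chi'}$ under the right side of \eqref{eq:u}. By multiplicativity, \eqref{eq:a} and the $\alpha$-invariance of $\chi'$, this pull-back is
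\[
\cF_\psi\big(\langle a(\varphi g),\alpha u\rangle-\langle a(g),u\rangle\big)=\cF_\psi(\langle\delta(g),u\rangle).
\]
It has no cohomology, by Lemma~\ref{lem:balls}(ii).
\end{proof}

\begin{prop}\label{prop:all}
Let $(\fL',\tau')$ be an inducing pair for $\pi$, and $\fL\supseteq\fL'$ a $\Pi$-order. Then \eqref{eq:map} is bijective.
\end{prop}
\begin{proof}
Let $\tau$ be the representation of $\Pi^{\mathbb Z}L$ induced from $\tau'$, and let $\fr'$ be the radical of $\fL'$. Choose an $\alpha$-stable ideal $\fn\subseteq\fr'$ of $\fL$ such that $N$ acts on $\tau$ by a character $\chi$ with $\fS(\chi)=\fL$. For instance, $\varpi^r\fL$ will do for large $r$. We use induction on $[\fL:\fL']+[\fL:\fn]$. By transitivity we may assume that $\fL'$ is a maximal proper $\Pi$-suborder of $\fL$.

We claim that $\fr'$ is an ideal of $\fL$ containing $\fr^2$. This is clear if $\fr'=\fr$. Otherwise $\fL=\fL'+\fr$. If we had $\fL=\fL'+\fr^2$, then $\fr=\fr'+\fr^m$ for all $m$, so that $\fr=\fr'$. Hence $\fr^2\subseteq\fL'$ by maximality, and the claim follows.

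Let $\fn'$ be the radical of the pairing of Lemma~\ref{lem:pair} on the ideal $\fz\cap\fr'$. It is an $\alpha$-stable ideal containing $\fn$.

Suppose that $\fn'\ne\fn$. Then $\tau'|_{N'}$ contains a character $\chi'$. As $\tau'|_{L'}$ is irreducible, we may move $\Pi$ in $\Pi L'$ so that it fixes $\chi'$. Put $\fS=\fS(\chi')$ and $\fS'=\fS\cap\fL'$. By Clifford theory, $\fS'$ and the $\chi'$-eigenspace of $\tau'$ form an inducing pair. For the representations induced from this pair, \eqref{eq:map} is bijective for $\fS'\subseteq\fL'$ and for $\fS\subseteq\fL$, by Proposition~\ref{prop:step}. It is bijective for $\fS'\subseteq\fS$ by induction, using the ideal $\fn'$. By transitivity it is bijective for $\fL'\subseteq\fL$.

We finish by showing that $\fn'=\fn$ is impossible. Assume it holds. Then $\fr^2\subseteq\fn$, since otherwise the last power of $\fr$ not contained in $\fn$ would lie in $\fn'$, by Lemma~\ref{lem:pair}. So $\fz=\fr$, and the pairing on $\fr'/\fn$ is non-degenerate. Consequently the character of $\tau'$ vanishes on $(1+\fr')\setminus N$.

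Suppose $\fL'$ has an idempotent $e\ne0,1$. The group $U=1+eM_n(F)(1-e)$ is the unipotent radical of a proper parabolic subgroup, and $U\cap\Pi^{\mathbb Z}L'\subseteq1+\fr'$. For $1+b\in U\cap N$ we have $\chi(1+b)=\chi(1+eb)=\chi(1+be)=1$. By the vanishing of the character, $\tau'$ has non-zero vectors fixed by $U\cap\Pi^{\mathbb Z}L'$. Then the Jacquet module $\pi_U$ is non-zero, which contradicts supercuspidality.

Hence $\fL'$ is local. If $\fr=\fr'$, the same argument shows that $\fL$ is local, and then $\fL=\cO+\fr=\fL'$. So $\fr\ne\fr'$, and by non-degeneracy there is an $x\in\fr\setminus\fr'$ with $\{x,\fr'\}=1$. The element $1+x\in L\setminus L'$ normalises $L'=\cO^\times(1+\fr')$ and fixes $\tau'|_{L'}$. This contradicts the irreducibility of $\Ind_{L'}^L\tau'$.
\end{proof}

\begin{thm}\label{thm:loc}
Let $(\fL,\tau)$ be an inducing pair for a totally ramified $\pi$. There is an irreducible representation $\tau_D$ of $\Pi^{\mathbb Z}D_\fL$, inducing $\JL(\pi)$, such that $H(\fL,\tau)$ is concentrated in degree $n-1$ and
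\[
H(\fL,\tau)\cong\tau_D^\vee\boxtimes\rec(\pi)^\vee\big(\tfrac{1-n}2\big)
\]
for the corrected action of $W_F$.
\end{thm}
\begin{proof}
Apply Proposition~\ref{prop:all} to $\fL\subseteq\fA$. By Lemma~\ref{lem:open} and Frobenius reciprocity, the target of \eqref{eq:map} is the space in (LT2). The subspace $\cM_\fL$ is defined over $F$ and is $\alpha$-stable. So $H(\fL,\tau)$ is a $\Pi^{\mathbb Z}D_\fL\times W_F$-submodule of $\JL(\pi)^\vee\boxtimes\rec(\pi)^\vee(\frac{1-n}2)$ from which the whole is induced. Since $\rec(\pi)$ and $\JL(\pi)$ are irreducible, the theorem follows.
\end{proof}

\section{The cohomology of wild Deligne--Lusztig spaces}

\begin{thm}\label{thm:main}
Let $(\fL,\chi)$ be a monomial inducing pair for a totally ramified $\pi$, and put $\eta(w)=((-1)^{n-1}\chi(\Pi))^{v(w)}$. Then $H_c^i(X_\fL,\cF_\chi)=0$ for $i\ne n-1$, and
\[
H_c^{n-1}(X_\fL,\cF_\chi)\cong(\rec(\pi)^\vee\otimes\eta)\big(\tfrac{1-n}2\big).
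\]
If $\chi|_L$ factors through $S_r$, then the $\chi$-part of the cohomology of $\widetilde X_{\fL,r}$ is the tensor product of this representation with the type $\Ind_L^K\chi$ of $\pi$.
\end{thm}
\begin{proof}
The representation $\Ind_L^K\chi$ induces $\pi|_{G^0}$, so it is irreducible and is the type of $\pi$. The last assertion thus follows from the first and \eqref{eq:ind}. By Lemma~\ref{lem:supp} and Theorem~\ref{thm:loc}, it remains to show that $\tau_D$ is a character with $\tau_D(\Pi)=(-1)^{n-1}\chi(\Pi)$.

Let $S=\chi(L)\subset\Ql^\times$. Then $\varphi$ and $\alpha$ act on $\bL_S$ and fix $S$ pointwise. By Lemma~\ref{lem:supp}, $H=H(\fL,\chi)$ is computed from the $S$-torsor of lifts $\tilde A\in\bL_S$ of points $A\in\cN_\fL$. The group $\bL(R^+)$ acts on this torsor by
\begin{equation}\label{eq:act}
\tilde A\longmapsto\alpha(\tilde u)\tilde A\tilde u^{-1},
\end{equation}
preserving $\nu$ and $\det A$. As $\fL$ is local, $\bL=\mathbb G_m\times\bL^1$. The first factor is central and connected, and acts trivially. The second is a copy of $\B^{\mathbb N}$, so by Lemma~\ref{lem:balls}(i) all its points induce the same map on $H$. Thus \eqref{eq:act} is the identity on $H$ for every $u\in\bL(\bar k)$.

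For $h\in D_\fL$ put $z(h)=\varphi(\tilde h)\alpha(\tilde h)^{-1}\in S$. By \eqref{eq:lambda}, $h$ acts on the torsor by $\tilde A\mapsto z(h)\,\alpha(\tilde h)\tilde A\tilde h^{-1}$. It therefore acts on $H$ by the scalar $z(h)^{-1}$. So $\tau_D$ is a character extending $z$. It follows that $\alpha$ acts on $H$ by a scalar $\varepsilon$, and $\tau_D(\Pi)=\varepsilon^{-1}\chi(\Pi)$.

The scalar $\varepsilon$ is unchanged if $\Pi$ is replaced by $\Pi l$ with $l\in L$. Indeed, $\tilde A\mapsto\tilde A\tilde l$ identifies the two torsors over $C$. It turns conjugation by $\Pi l$ into $\tilde A\mapsto\alpha(\tilde l)\alpha(\tilde A)\tilde l^{-1}$, which differs from $\alpha$ by \eqref{eq:act}.

Let $I=\fA^\times$, with Greenberg group $\mathbf I$, and let $\tau_\fA$ be the representation of $\Pi^{\mathbb Z}I$ induced from $\chi$. It is irreducible on $I$, so its character does not vanish identically on $\Pi I$, and hence not on $\Pi L$. We may therefore assume that $\Pi$ is separable over $F$ and that $\operatorname{tr}\tau_\fA(\Pi)\neq0$. As $\fA$ is the only Iwahori order normalised by $\Pi$, the Frobenius formula \cite[Theorem A.14]{BHI} shows that this trace is the character value $\Theta_\pi(\Pi)$. Thus
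\begin{equation}\label{eq:chars}
\Theta_\pi(\Pi)=\chi(\Pi)\sum_x\chi(x^{-1}\alpha(x)),\qquad
\Theta_{\JL(\pi)}(\Pi)=\tau_D(\Pi)\sum_yz(y^{-1}\alpha(y)),
\end{equation}
where $x$ and $y$ run through the $\alpha$-fixed points of $I/L$ and $\cO_D^\times/D_\fL$.

By Lang's theorem, both index sets are the set of points of $\mathbf I/\bL$ fixed by $\varphi$ and $\alpha$. Let $y=xl$ with $l\in\bL(\bar k)$. From $\varphi(y)=\alpha(y)$ we get
\[
u:=x^{-1}\alpha(x)=\varphi(l)\alpha(l)^{-1},\qquad u':=y^{-1}\alpha(y)=l^{-1}\varphi(l).
\]
Choose a lift $\tilde l$ and define $\tilde u,\tilde u'$ by the same formulas. Since $\varphi(\tilde u)=\chi(u)\tilde u$ by \eqref{eq:lambda},
\[
z(u')=\varphi(\tilde u')\alpha(\tilde u')^{-1}=\varphi(\tilde l)^{-1}\varphi(\tilde u)\alpha(\tilde l)=\chi(u).
\]
So the two sums in \eqref{eq:chars} are equal, and they are non-zero. The relation $\Theta_{\JL(\pi)}(\Pi)=(-1)^{n-1}\Theta_\pi(\Pi)$ now gives the value of $\tau_D(\Pi)$.
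\end{proof}

\begin{exa}
Let $F$ have characteristic $p$, let $E=F[\Pi]$, and let $\beta\in E$ have valuation $1-2s<0$, prime to $n$. The Carayol representations attached to $\beta$ have $\fL=\cO_E+\fP^s$ and $\chi(1+y)=\psi_F(\operatorname{tr}\beta y)$ on $1+\fP^s$, where the additive character $\psi_F$ induces $\psi$ on $k$. We may take $b_j=\Pi^se_{jj}$ for $j<n$, and $b_n=1$. Then $\cF_\chi$ is the product of the Lang sheaf of $\chi|_{\cO_E^\times}$ at $\Pi+x_n$ and an Artin--Schreier sheaf which is linear in $x_1,\dots,x_{n-1}$.

Suppose that $s=1$, that $\Pi$ is a monomial matrix, that $\beta=\Pi^{-1}$, and that $\chi$ is trivial on $k^\times$. Put $y_j=(1+x_j)/x_n$ for $j<n$ and $y_n=1/x_n$. The sheaf becomes $\cF_\psi(\sum y_j)$ on a part of $\prod y_j=-1/\varpi$. We recover the known description of the parameter of a simple supercuspidal representation by a Kloosterman sheaf (cf.~\cite{HNY}).
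\end{exa}

\section{A model over the residue field}\label{sec:res}

We keep the hypotheses of Theorem~\ref{thm:main}. For $r\ge2$, the Greenberg functor gives an affine variety $Z_r$ over $k$ with
\[
Z_r(R)=\{(A,u,\zeta)\in\fL(R)/\varpi^r\times(\W(R)/\varpi^r)^\times\times R\mid\det A=u(\varpi-[\zeta])\}.
\]
Where $\zeta\ne0$, the matrix $A$ is invertible, so $\cF_\chi(A)$ is defined there for large $r$. The Weil group of $k((\zeta))$ is identified by tilting with that of $F_\infty=F(\varpi^{1/p^\infty})$. In characteristic $p$ this is all of $W_F$.

\begin{thm}\label{thm:res}
For large $r$, the stalk at $(\Pi,1,0)$ of the nearby cycles of $\cF_\chi(A)$ along $\zeta:Z_r\to\mathbb A^1$ is concentrated in degree $n-1$. It is the restriction to $W_{F_\infty}$ of $(\rec(\pi)^\vee\otimes\eta)(\frac{1-n}2)$.
\end{thm}
\begin{proof}
Let $Y=\cM_\fL/L$, which is smooth. By Poincar\'e duality, Lemma~\ref{lem:supp} and Theorem~\ref{thm:main} for $\chi^{-1}$, the ordinary cohomology $H^i(Y,\cF_\chi)$ is also given by the formula of that theorem. We compare it with the stalk. By \cite[\S3]{Ber}, the latter is the cohomology of the residue disc $T$ of $(\Pi,1,0)$ in the fibre over $\zeta=\varpi^\flat\in C^\flat$.

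Put $\xi=\varpi-[\zeta]$ and $B_r=\xi+\varpi^r\cO^\circ$. Let $\widetilde T$ consist of the pairs $(A,u)\in(\Pi+\fL^\circ)\times(1+\cO^\circ)$ with $\det A\equiv u\xi$ modulo $\varpi^r$. Then $\widetilde T\to T$ is a torsor under $\varpi^r(\fL\oplus\cO)^\circ$. The map $(A,u)\mapsto(A,u^{-1}\det A)$ identifies $\widetilde T$ with $\cN_\fL\times_{\Spd F}B_r$. Applying Lemma~\ref{lem:balls}(i) twice, we get
\[
R\Gamma(T,\cF_\chi)=R\Gamma(Y\times_{\Spd F}B_r,\cF_\chi).
\]
Restriction to the fibre over $\xi\in B_r$ is $W_{F_\infty}$-equivariant. We show that it is an isomorphism for large $r$.

Exhaust $Y$ by quasi-compact opens $Y_t$ defined over $F$, and work modulo $\ell^m$. The direct images from $Y_t$ commute with base change, and they are the finite Galois modules $H^i(Y_t,\cF_\chi)$ \cite[Proposition 6.1.1]{Hub}. An inverse sequence of finite groups with finite limit is pro-isomorphic to its limit. By Lemma~\ref{lem:balls}(i), it therefore suffices that the modules $H^i(Y,\cF_\chi)$ pull back to extensions of constant sheaves on $B_r$.

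Inertia acts through a finite quotient on the integral cohomology of $Y$, because this is finitely generated and $\rec(\pi)$ is smooth. The groups modulo $\ell^m$ are extensions of subquotients of the integral ones. So we need only that one finite \'etale cover of $\Spd F$, independent of $m$, splits over $B_r$. Now $B_r$ lies in the affinoid perfectoid space $\xi+\varpi^r\W(R^+)$. The inverse limit of these spaces is the geometric point $\xi$, so the cover splits for large $r$.
\end{proof}

\section{Further directions}

Our method needs an element of valuation one normalising the type, and so it is confined to totally ramified representations. The parameters of the others are reached only through the reduction in \cite{BHeff}. It would be desirable to combine the spaces $\widetilde X_{\fL,r}$ with unramified Deligne--Lusztig induction, so as to treat all supercuspidal representations by a single construction.

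We have not shown that $\cM_\fL$ contains an affinoid with smooth reduction carrying the same representation, as happens in \cite{BW,IT,Tok,Oni}. The rank one sheaf on $X_\fL$ seems a natural place to look for the equations of such a reduction. In characteristic zero, Theorem~\ref{thm:res} sees only $W_{F_\infty}$, and such equations would give a model over the residue field for the whole Weil group.

Finally, the assignment $(\fL,\chi)\mapsto H_c^{n-1}(X_\fL,\cF_\chi)$ is purely local, while our proof that it gives the Langlands correspondence rests on (LT2). Can one prove directly that this representation is irreducible and has the right $\varepsilon$-factors of pairs?

\end{document}
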